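\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CP}{\mathcal P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\begin{document}

\title[The Waring--Goldbach problem in five variables]{Sums of two prime squares and the Waring--Goldbach problem in five variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

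\begin{abstract}
We prove that for $k=3,4,5$, every large integer satisfying the natural congruence conditions is a sum of three squares, a cube, and a $k$-th power of primes. Together with the classical case of four squares and one further power, this settles the Waring--Goldbach problem in five variables whenever the reciprocals of the exponents add up to more than $2$. We also show that every large even integer is a sum of two squares and four cubes of primes. Both results come from a structural one: almost all admissible multiples of a suitable highly divisible integer are sums of two squares of primes. Its proof adapts an orthogonality argument that Frantzikinakis used for finitely generated multiplicative actions.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Waring--Goldbach equation} has the form
\[
n=p_1^{k_1}+\cdots+p_s^{k_s},
\]
where $n$ and $k_1,\ldots,k_s\geq 2$ are given and the unknowns are primes. We call $\sum_i 1/k_i$ its \emph{weight}. The classical circle method needs weight larger than $2$, since otherwise even square-root cancellation does not dispose of the minor arcs. This requires at least five variables, and for $s=5$ the possible exponents are
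\begin{equation}\label{E:list}
(2,2,2,2,k)\ \text{ with }k\geq 2,\qquad (2,2,2,3,3),\qquad (2,2,2,3,4),\qquad (2,2,2,3,5).
\end{equation}

The first family is covered by the method of Hua \cite{Hua38}. Four squares have an almost optimal mean value, and the remaining variable supplies the saving on the minor arcs. In the other three cases no variable can be spared, because deleting any one of them leaves weight below $2$. The existing approximations allow a variable to be composite. Br\"udern and Kawada \cite{BK} solved $x^2+y^3+z^k=n$, $k=3,4,5$, for almost all admissible $n$, with two primes and one almost prime. The situation is similar for two squares and four cubes, where one has had to admit an almost prime \cite{Cai} or add a bounded number of powers of $2$ \cite{Liu}. See \cite{LCLZ} for recent work on other equations with two squares. To our knowledge, none of these four equations had been solved in primes for all large admissible $n$.

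Our goal is to do so. For example, we show that every large odd $n$ can be written as
\[
n=p_1^2+p_2^2+p_3^2+p_4^3+p_5^5,
\]
an equation of weight $61/30$.

The starting point is an idea of Frantzikinakis \cite[Sections 6.2 and 8.1]{Fr}. He observed that the orthogonality criterion of Daboussi and K\'atai \cite{DD,Ka} can remove a factor that is not multiplicative at all, provided that the factor is unchanged when one prime multiplier is exchanged for another. In his setting the relevant identity is $T_{pn}=T_{p'n}$, and what survives is an average over linear forms that is controlled by uniformity norms. In ours it is
\begin{equation}\label{E:swap}
a(|\pi v|^2)=a(|\bar\pi v|^2),\qquad \pi,v\in\Z[i],
\end{equation}
which holds for every sequence $a$. It lets us remove all the variables of the equation except for two squares.

The primes are too sparse for this argument to work on typical solutions. We therefore force the sum of the two squares to have many Gaussian prime factors. Erd\H{o}s \cite{Er} already used integers with many prime factors $\equiv1\pmod 4$ to produce many representations by two prime squares. Products of such primes also appear, along with the half-dimensional sieve, in the recent preprint \cite{Two}. Gaussian multipliers were combined with Gowers norms by Frantzikinakis and Host \cite{FH}, and for primes by Green and Sawhney \cite{GS}. The deep input in our proof is the $U^3$ estimate for the von Mangoldt function due to Leng \cite{Le}, which builds on work of Tao and Ter\"av\"ainen \cite{TT}.

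\subsection*{Notation and conventions}
We write $[N]:=\{1,\ldots,N\}$, $e(\theta):=e^{2\pi i\theta}$, and $\E$ for the average over a finite set. The letters $p,\ell$ denote rational primes, and $\sum^*_a$ runs over the reduced residues modulo $q$. Estimates containing $\eps$ hold for every $\eps>0$, and $c$ is a small positive constant that may change between occurrences. For $f\colon\Z\to\C$ and $u\in\Z[i]$ we let
\[
f^{\otimes}(u):=f(\Re u)\,f(\Im u).
\]
A Gaussian integer is \emph{primitive} if no rational prime divides it. Finally, $\vartheta(x):=\log x$ if $x$ is prime and $\vartheta(x):=0$ otherwise, and
\[
\Lambda_y(x):=\prod_{\ell<y}\frac{\ell}{\ell-1}\,\mathbf 1_{\ell\nmid x},\qquad x\in\Z.
\]

\section{Main results and applications}

\subsection{Waring--Goldbach equations}
Our first result deals with the three exceptional entries of \eqref{E:list}.

\begin{theorem}[Five variables]\label{T:Five}
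Let $k\in\{3,4,5\}$ and let $n$ be a sufficiently large odd integer. If $k=4$, assume also that $n\not\equiv1\pmod 3$. Then
\[
n=p_1^2+p_2^2+p_3^2+p_4^3+p_5^k
\]
has at least $n^{5/6+1/k-o(1)}$ solutions in primes.
\end{theorem}

The congruence conditions are necessary for a solution in primes larger than $3$, and the exponent $5/6+1/k$ is the expected one.

\begin{theorem}[Two squares and four cubes]\label{T:Six}
Every sufficiently large even integer $n$ can be written as
\[
n=p_1^2+p_2^2+p_3^3+p_4^3+p_5^3+p_6^3
\]
with $p_1,\ldots,p_6$ prime.
\end{theorem}

The thresholds for $n$ are ineffective, and we do not obtain asymptotic formulas.

\subsection{A structural result for sums of two prime squares}

\begin{definition}
A positive integer $m$ is \emph{admissible} if $m\equiv2\pmod{24}$, $m\not\equiv\pm1\pmod5$, and $m$ has no prime factor $\equiv3\pmod4$.
\end{definition}

If $p,p'>5$ are distinct, then $p^2+p'^2$ is admissible. Most admissible integers are not of this form, as there are too few pairs of primes. The picture is reversed along the multiples of a well chosen integer.

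\begin{theorem}\label{T:Structure}
Let $A\geq1$, let $X$ be sufficiently large in terms of $A$, and put $L:=\log X$. There exists a squarefree integer $D\leq\exp(L^{1/20})$ such that:
\begin{enumerate}[(i)]
\item every prime factor of $D$ is $\equiv1\pmod4$ and larger than $L^A$;
\item at most $X/(DL^A)$ admissible multiples of $D$ in $[1,X]$ are not sums of two squares of primes.
\end{enumerate}
\end{theorem}

\section{Proof strategy and main ideas}

\subsection{Proof sketch of Theorem \ref{T:Structure}}
If $D$ is a product of $t$ split primes, there are $2^t$ non-associate Gaussian integers $\alpha$ of norm $D$. Let $F$ be the difference between $\vartheta^\otimes$ and a sieve model for it. By \eqref{E:swap}, for any sequence $a$ we have
\[
\E_\alpha\sum_v a(|\alpha v|^2)F(\alpha v)=\sum_v a(D|v|^2)\,\E_\alpha F(\alpha v).
\]
The Cauchy--Schwarz inequality removes $a$ and leaves the correlations $\sum_vF(\alpha v)F(\alpha'v)$. For $\alpha\neq\alpha'$ these involve four pairwise independent linear forms, so the $U^3$ norm controls them. The diagonal terms cost $2^{-t}L^4$. Thus $t$ has to grow with $X$, and we need a $U^3$ bound that beats every fixed power of $D$. Leng's theorem provides one, once a possible Siegel zero is taken into account.

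We also need the model to be large on almost every orbit $\{\alpha v\}$. We arrange this by choosing the prime factors of $D$ at random. The details are in Section \ref{S:Structure}.

\subsection{Proof sketch of Theorems \ref{T:Five} and \ref{T:Six}}
Let $m$ be $n$ minus all the terms except for two squares. We show that $m$ is well distributed in progressions to moduli slightly beyond $\sqrt n$. The half-dimensional sieve then makes $m$ an admissible multiple of $D$ for many choices of the variables. It remains to check that $m$ seldom falls in the exceptional set of Theorem \ref{T:Structure}. This calls only for an upper bound, so at that stage we may replace primes by integers and use the stronger exponential sum estimates available for them. See Sections \ref{S:Remaining} and \ref{S:End}.

\section{Background and preliminary results}

\subsection{Gowers norms}
We use the standard normalized norms $U^3(\Z/M\Z)$ and $U^3[N]$, as in \cite[Definition 1.1]{TT}. The first fact is the generalized von Neumann inequality; see \cite[Theorem 2.3]{GW}.

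\begin{proposition}\label{P:vN}
Let $M$ be prime and let $\psi_1,\ldots,\psi_4$ be pairwise independent linear forms on $(\Z/M\Z)^2$. Then for all $f_1,\ldots,f_4\colon\Z/M\Z\to\C$,
\[
\Big|\E_v\prod_{j=1}^4f_j(\psi_j(v))\Big|\leq\norm{f_1}_{U^3(\Z/M\Z)}\prod_{j=2}^4\norm{f_j}_\infty.
\]
\end{proposition}

Given $N$, let $Q:=\exp((\log N)^{1/10})$. A \emph{Siegel zero} is a real zero $\beta>1-c_0/\log Q$ of $L(\cdot,\chi)$, where $\chi$ is a real primitive character of conductor $q_0<Q$ and $c_0$ is a small absolute constant. There is at most one. If it exists, put
\[
\Lambda_{\rm Si}(x):=\Lambda_Q(x)\big(1-\chi(x)x^{\beta-1}\big).
\]
Otherwise put $\Lambda_{\rm Si}:=\Lambda_Q$ and $q_0:=\infty$.

\begin{proposition}[{\cite[Theorem 2]{Le}, \cite[Theorem 2.5]{TT}}]\label{P:Leng}
There is an absolute constant $c_1>0$ such that
\[
\norm{\Lambda-\Lambda_{\rm Si}}_{U^3[N]}\ll\exp(-(\log N)^{c_1}),\qquad
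\norm{\Lambda_{\rm Si}-\Lambda_Q}_{U^3[N]}\ll q_0^{-c_1},
\]
where $\Lambda$ is the von Mangoldt function.
\end{proposition}

We also use the classical bound $1-\beta\gg1/q_0$; see \cite[Chapter 14]{Da2}.

\subsection{Two sieves}
Consider a finite set with non-negative weights, in which certain elements are declared \emph{bad} for each prime $\ell$ of a set $\CP$. For $d$ a product of distinct primes of $\CP$, write the weight of the elements that are bad for all $\ell\mid d$ as $Zh(d)+r_d$, with $h$ multiplicative. Let $S(y)$ be the weight of the elements that are bad for no $\ell<y$.

\begin{proposition}[{\cite[Chapters 6, 11, 14]{FI}, \cite{Iw}}]\label{P:Sieve}
\leavevmode
\begin{enumerate}[(i)]
\item If $0\leq h(\ell)\leq\min(9/\ell,8/9)$, then for $\sigma$ larger than an absolute constant,
\[
S(y)=Z\big(1+O(e^{-\sigma})\big)\prod_{\ell\in\CP,\,\ell<y}(1-h(\ell))+O\Big(\sum_{d\leq y^\sigma}|r_d|\Big).
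\]
\item Suppose that $\CP$ consists of the primes $\ell\geq7$ with $\ell\equiv3\pmod4$, that $0\le h(\ell)\leq1/2$, and that $h(\ell)=1/\ell+O(\ell^{-4/3})$. Then for fixed $\sigma>1$ and large $y$,
\[
S(y)\geq cZ(\log y)^{-1/2}-\sum_{d\leq y^\sigma}|r_d|.
\]
\end{enumerate}
In both parts $d$ runs over the squarefree products of primes of $\CP$ below $y$.
\end{proposition}

\subsection{Exponential sums}
Fix $k\geq2$ and let
\begin{equation}\label{E:fg}
f(\theta):=\sum_{P<x\leq2P}e(\theta x^k),\qquad g(\theta):=\sum_{P<p\leq2P}(\log p)\,e(\theta p^k).
\end{equation}
For $(a,q)=1$ we have the following estimates, where $C$ depends only on $k$:
\begin{align}
f(a/q+\beta)&\ll Pq^{-1/k}(1+P^k|\beta|)^{-1}+q^{1/2+\eps}(1+P^k|\beta|)^{1/2},\label{E:major}\\
\textstyle\int_0^1|f|^4&\ll P^{2+\eps},\label{E:fourth}\\
\E_{u\in(\Z/q\Z)^\times}\,e(au^k/q)&\ll q^{-1/2+\eps},\label{E:complete}\\
g(a/q)&\ll q^\eps(\log P)^{C}\big(Pq^{-1/2}+P^{4/5}+(qP)^{1/2}\big),\label{E:Ren}\\
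g(a/q)&\ll P^{1+\eps}\big(q^{-1}+P^{-1/2}+qP^{-k}\big)^{4^{1-k}}.\label{E:Harman}
\end{align}
These are taken, in order, from \cite[Theorems 4.1 and 4.2]{Va}, \cite[Lemma 2.5]{Va}, \cite[Lemma 8.5]{Hua65}, \cite[Theorem 1.1]{Ren}, and \cite[Theorem 1]{Ha}.

Given $n$ and $1\leq R\leq n$, let $\fM(R)$ be the set of $\theta\in\mathbb R/\Z$ with $|q\theta-a|\leq R/n$ for some $q\leq R$ and $(a,q)=1$. Also let
\[
\norm{H}_R^2:=\sum_{R<q\leq2R}\ \sideset{}{^*}\sum_a|H(a/q)|^2.
\]

\begin{lemma}\label{L:mean}
Let $H(\theta)=\sum_{m\leq n}b_me(m\theta)$ and $B:=R\norm b_2^2+n^\eps\norm b_1^2$. Then
\[
\norm H_R^2\ll RB,\qquad \int_{\fM(R)}|H|^2\ll\frac{RB}{n},\qquad \norm H_R^2\ll(n+R^2)\norm b_2^2.
\]
\end{lemma}

\begin{proof}
For every $\beta$, orthogonality gives
\[
\sum_{a\bmod q}|H(a/q+\beta)|^2\leq q\sum_{m\equiv m'\bmod q}|b_mb_{m'}|.
\]
By the divisor bound, the last sum contributes $O(B)$ when added over $q\leq2R$. This gives the first estimate. It also gives the second, as $|\beta|\leq R/(qn)$ on the arcs with denominator $q$. The third is the large sieve inequality.
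\end{proof}

\section{Sums of two prime squares -- Proof of Theorem \ref{T:Structure}}\label{S:Structure}

Throughout this section $A$ is fixed and $X$ is large. We set
\[
N:=\lfloor\sqrt X\rfloor,\qquad \kappa:=\tfrac1{10}\min(c_1,\tfrac1{10}),\qquad Y:=\exp(L^\kappa),\qquad z:=L^{A+5},
\]
and take $Q$ as in Proposition \ref{P:Leng}. Note that $z<Y<Q$. We fix an absolute constant $\sigma\geq1$ for which the term $O(e^{-\sigma})$ in Proposition \ref{P:Sieve}(i) has modulus at most $1/2$.

\subsection{A model for the primes}
The next lemma chooses the model and the number of prime factors of $D$ together.

\begin{lemma}\label{L:model}
There exist an integer $t\in[L^{\kappa/2},2L^{3\kappa}]$, a number $\eta\in(0,1]$, and a function $\Lambda'$ on $[N]$, such that $\eta\Lambda_Q\leq\Lambda'\ll L$ and
\begin{equation}\label{E:model}
2^{-t}\leq\eta^4z^{-2},\qquad\norm{\vartheta-\Lambda'}_{U^3[N]}\leq\eta^4z^{-2}(2Y)^{-3t}.
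\end{equation}
\end{lemma}

\begin{proof}
Changing a function by $O(L)$ at $O(\sqrt N)$ points changes its $U^3[N]$ norm by $O(LN^{-1/16})$. So we may replace $\Lambda$ by $\vartheta$ in Proposition \ref{P:Leng}, and we may modify $\Lambda_{\rm Si}$ at $x=1$.

Suppose first that $q_0\geq\exp(L^{2\kappa})$. Take $\Lambda':=\Lambda_Q$, $\eta:=1$, and $t:=\lceil L^{\kappa/2}\rceil$. The norm in \eqref{E:model} is $O(\exp(-c_1L^{2\kappa}))$, while $(2Y)^{3t}=\exp(O(L^{3\kappa/2}))$. Hence \eqref{E:model} holds.

Suppose now that $q_0<\exp(L^{2\kappa})$. Take $\Lambda':=\Lambda_{\rm Si}$, except that $\Lambda'(1):=\Lambda_Q(1)$. For $x\geq2$ we have
\[
1-\chi(x)x^{\beta-1}\geq1-2^{\beta-1}\gg1/q_0,
\]
so we can take $\eta:=\exp(-2L^{2\kappa})$. Let $t:=\lceil L^{3\kappa}\rceil$. The norm in \eqref{E:model} is now $O(\exp(-L^{5\kappa}))$, while $(2Y)^{3t}=\exp(O(L^{4\kappa}))$. Again \eqref{E:model} holds.
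\end{proof}

From now on we restrict $\vartheta$ to $[N]$. We extend $\vartheta$ and $\Lambda'$ to even functions on $\Z$ that vanish at $0$ and outside $[-N,N]$.

\subsection{Choice of the multipliers}
For odd squarefree $d$, let
\[
C_d:=\{\tau\in\Z[i]/(d)\colon\tau\bar\tau=1\}.
\]
Then $C_d=\prod_{\ell\mid d}C_\ell$ and $|C_\ell|=\ell\pm1$. The homomorphism $\gamma\mapsto\gamma/\bar\gamma$ from $(\Z[i]/(d))^\times$ to $C_d$ has kernel $(\Z/d\Z)^\times$, and comparing orders shows that it is onto.

\begin{lemma}\label{L:multipliers}
There exist Gaussian primes $\pi_1,\ldots,\pi_t$, whose norms are distinct rational primes in $(Y,2Y]$, such that
\begin{equation}\label{E:bias}
\Big|\prod_{j=1}^t\frac{1+\psi(\pi_j/\bar\pi_j)}2\Big|\leq z^{-4\sigma}
\end{equation}
for every odd squarefree $d\leq z^\sigma$ and every non-trivial character $\psi$ of $C_d$.
\end{lemma}

\begin{proof}
Choose the $\pi_j$ independently and uniformly among the Gaussian primes $\pi\equiv1\pmod{2+2i}$ whose norm is a prime in $(Y,2Y]$. The norms are distinct with probability $1-o(1)$.

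The number $z^\sigma$ is a fixed power of $\log Y$. By the Siegel--Walfisz theorem for $\Q(i)$ \cite{Mi}, the prime $\pi$ lies in each invertible class modulo $d$ with the same probability, up to an error $O(\exp(-c\sqrt{\log Y}))$. Thus the expectation of $\psi(\pi/\bar\pi)$ has modulus at most $1/2$, and that of $|(1+\psi(\pi/\bar\pi))/2|^2$ is at most $3/4$.

By Markov's inequality, \eqref{E:bias} fails for a given pair $(d,\psi)$ with probability at most $z^{8\sigma}(3/4)^t$. There are at most $z^{3\sigma}$ pairs, and $t\geq L^{\kappa/2}$. So with probability $1-o(1)$ it fails for none.
\end{proof}

Fix such primes and put $D:=\prod_j|\pi_j|^2$. Then $D\leq(2Y)^t\leq\exp(L^{1/20})$, and part (i) of Theorem \ref{T:Structure} holds.

Let $\CA$ be the set of the $2^t$ products $\prod_j\pi_j'$ with $\pi_j'\in\{\pi_j,\bar\pi_j\}$. Its elements are primitive, have norm $D$, and are pairwise non-associate. For $\alpha,\alpha'\in\CA$, consider the linear forms in $v\in\Z[i]\cong\Z^2$ given by
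\begin{equation}\label{E:forms}
\Re(\alpha v),\quad\Im(\alpha v),\quad\Re(\alpha'v),\quad\Im(\alpha'v).
\end{equation}
The determinant of any two of them is, up to sign, one of $D$, $\Re(\alpha\bar\alpha')$, $\Im(\alpha\bar\alpha')$. These integers have modulus at most $D$. They are non-zero when $\alpha\neq\alpha'$, since otherwise $\alpha/\alpha'\in\{\pm1,\pm i\}$. We write
\[
\mathsf Mf(v):=\E_{\alpha\in\CA}\,f^\otimes(\alpha v),\qquad V:=\{v\in\Z[i]\colon D|v|^2\leq X\}.
\]

\subsection{The model is large on almost every orbit}
We treat the primes below $z$ for each $v$ separately, and those in $[z,Q)$ on average.

\begin{lemma}\label{L:small}
If $v$ is primitive and $m:=D|v|^2$ is admissible, then $\mathsf M\Lambda_z(v)\geq1/L$.
\end{lemma}

\begin{proof}
Since $m\equiv2\pmod4$, both coordinates of every $\alpha v$ are odd. For odd $\ell<z$, call $\alpha$ bad if $\ell$ divides a coordinate of $\alpha v$. Give each $\alpha\in\CA$ weight $2^{-t}$.

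Let $\alpha_0:=\prod_j\bar\pi_j$. Then $\alpha/\alpha_0$ defines an element of $C_d$, and $\E_\alpha\psi(\alpha/\alpha_0)$ is the product in \eqref{E:bias}. Fourier expansion on $C_d$ shows that the sieve set-up holds with $Z=1$ and $|r_d|\leq d^2z^{-4\sigma}$ for $d\leq z^\sigma$. Here $h(\ell)$ is the proportion of $\tau\in C_\ell$ for which $u:=\tau\alpha_0v$ has a coordinate equal to $0$ modulo $\ell$.

If $\ell\mid m$, then $u$ is non-zero modulo $\ell$ and has norm $0$, so $h(\ell)=0$. If $\ell\nmid m$, then $\tau\mapsto u$ is injective and takes values in the circle $u_1^2+u_2^2=m$. This circle has at most four points on the axes, and none if $m$ is a quadratic non-residue. Admissibility therefore gives $h(3)=h(5)=0$, and $h(\ell)\leq4/(\ell-1)$ for $\ell\geq7$.

By Proposition \ref{P:Sieve}(i), the proportion of $\alpha$ that are never bad is at least
\[
c(\log z)^{-4}-O(z^{-\sigma})\geq1/L.
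\]
For these $\alpha$ we have $\Lambda_z^\otimes(\alpha v)\geq1$.
\end{proof}

\begin{lemma}\label{L:medium}
We have $\sum_{v\in V}|\mathsf M\Lambda_Q(v)-\mathsf M\Lambda_z(v)|^2\ll L^2X/(zD)$.
\end{lemma}

\begin{proof}
Expand the square as an average over $\alpha,\alpha'\in\CA$. The terms with $\alpha=\alpha'$ contribute $O(2^{-t}L^4X/D)$, which is acceptable by \eqref{E:model}. Fix $\alpha\neq\alpha'$ and $y,y'\in\{z,Q\}$. We claim that
\begin{equation}\label{E:fund}
\sum_{v\in V}\Lambda_y^\otimes(\alpha v)\Lambda_{y'}^\otimes(\alpha'v)=\frac{\pi X}D\prod_{\ell<Q}\mu_\ell(y,y')+O\Big(\frac X{zD}\Big),
\end{equation}
where $\mu_\ell(y,y')$ is the mean over $v\in\Z[i]/(\ell)$ of the factor that $\ell$ contributes to the summand.

Indeed, the forms \eqref{E:forms} are non-zero modulo every prime, so the bad $v$ for $\ell$ fill at most four lines modulo $\ell$. If these cover the plane, then the sum and the product both vanish. Otherwise $h(\ell)\leq\min(4/\ell,8/9)$. Each class modulo $d$ contains $\pi X/(Dd^2)+O(\sqrt X)$ points of $V$, so $r_d\ll d^2\sqrt X$. Now apply Proposition \ref{P:Sieve}(i) with the primes below $Q$ and level $X^{1/10}$. Its errors are $O(\exp(-cL^{9/10})X/D+X^{4/5})$, and the normalizing factors are $O(L^4)$. This proves \eqref{E:fund}.

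The product over $\ell<z$ does not depend on $y,y'$ and is $O((\log z)^4)=O(L)$. For $\ell\geq z$ we have $\mu_\ell=1+O(\ell^{-2})$, unless $\ell$ divides one of the determinants of \eqref{E:forms}. There are at most $L$ such primes, and for them $\mu_\ell=1+O(\ell^{-1})$. Thus the product over $\ell\geq z$ is $1+O(L/z)$. The main terms cancel in the alternating sum over the four pairs $(y,y')$, and the lemma follows.
\end{proof}

\subsection{The orthogonality argument}
We now compare the primes with their model.

\begin{proposition}\label{P:orth}
We have $\sum_{v\in\Z[i]}|\mathsf M\vartheta(v)-\mathsf M\Lambda'(v)|^2\ll\eta^4X/(zD)$.
\end{proposition}

\begin{proof}
Let $F:=\vartheta^\otimes-\Lambda'^\otimes$. The left side equals
\[
\E_{\alpha,\alpha'\in\CA}\sum_vF(\alpha v)F(\alpha'v).
\]
The terms with $\alpha=\alpha'$ contribute $O(2^{-t}L^4X/D)$, which is acceptable by \eqref{E:model}.

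Fix $\alpha\neq\alpha'$ and write
\[
F(u)=(\vartheta-\Lambda')(\Re u)\,\vartheta(\Im u)+\Lambda'(\Re u)\,(\vartheta-\Lambda')(\Im u).
\]
The inner sum splits into four sums of the form
\[
\Sigma:=\sum_{\substack{u,u'\in\Z[i]\\ \alpha'u=\alpha u',\ \alpha\mid u}}f_1(\Re u)f_2(\Im u)f_3(\Re u')f_4(\Im u').
\]
Each $f_j$ is $O(L)$ and supported in $[-N,N]$, and one of $f_1,f_2$ is $\vartheta-\Lambda'$. The indicator of $\alpha\mid u$ is an average of additive characters of $\Z[i]$. So we may drop this condition at the price of multiplying $f_1$ and $f_2$ by linear phases.

Choose a prime $M\in(6DN,12DN]$ and regard the $f_j$ as functions on $\Z/M\Z$. Since $M>4N$, the linear phases do not affect their $U^3(\Z/M\Z)$ norms. By the triangle inequality, the norm of $\vartheta-\Lambda'$ is $O(\norm{\vartheta-\Lambda'}_{U^3[N]})$.

On the support we have $|\alpha'u-\alpha u'|<M$, so the equation $\alpha'u=\alpha u'$ is equivalent to the congruence modulo $M$. As $\alpha$ is invertible modulo $M$, the solutions of this congruence are the pairs $(\alpha v,\alpha'v)$ with $v\in\Z[i]/(M)$. The forms \eqref{E:forms} remain pairwise independent modulo $M$, because $M>D$. Proposition \ref{P:vN} and \eqref{E:model} now give
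\[
\Sigma\ll M^2L^3\norm{\vartheta-\Lambda'}_{U^3[N]}\ll D^2XL^3\cdot\eta^4z^{-2}D^{-3}\ll\frac{\eta^4X}{zD}.\qedhere
\]
\end{proof}

\subsection{End of the proof}
Let $m\leq X$ be an admissible multiple of $D$ that is not a sum of two squares of primes. The integer $m/D$ is $\equiv2\pmod4$ and has no prime factor $\equiv3\pmod4$. Hence $m=D|v|^2$ for some primitive $v\in V$, and $\mathsf M\vartheta(v)=0$. Different $m$ give different $v$.

By Lemma \ref{L:small}, one of the following holds.
\begin{itemize}
\item We have $\mathsf M\Lambda_z(v)-\mathsf M\Lambda_Q(v)\geq1/(2L)$. By Lemma \ref{L:medium}, there are $O(L^4X/(zD))$ such $v$.
\item We have $\mathsf M\Lambda_Q(v)\geq1/(2L)$. The coordinates of each $\alpha v$ lie in $[-N,N]$, so $\mathsf M\Lambda'(v)-\mathsf M\vartheta(v)\geq\eta^2/(2L)$. By Proposition \ref{P:orth}, there are $O(L^2X/(zD))$ such $v$.
\end{itemize}
Since $z=L^{A+5}$, this proves part (ii) of Theorem \ref{T:Structure}. \qed

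\section{Distribution of the remaining variables}\label{S:Remaining}

From now on $X=n$, $L=\log n$, and $A$ is a sufficiently large absolute constant. We let $D$ be given by Theorem \ref{T:Structure}. It satisfies $D=n^{o(1)}$ and has at most $L$ prime factors. We treat two cases in parallel.
\begin{itemize}
\item \textbf{Case I} (Theorem \ref{T:Five}): $s=3$, $(k_1,k_2,k_3)=(3,2,k)$, and $P_i=n^{1/k_i}/8$.
\item \textbf{Case II} (Theorem \ref{T:Six}): $s=4$, all $k_i=3$, $P_1=P_2=n^{1/3}/8$, and $P_3=P_4=P_1^{4/5}$.
\end{itemize}
Define $f_i,g_i$ by \eqref{E:fg} with parameters $k_i,P_i$, and write
\[
F:=\prod_if_i=\sum_mr(m)e(m\theta),\qquad G:=\prod_ig_i=\sum_mw(m)e(m\theta),\qquad W:=\prod_iP_i.
\]
Then $0\leq w\leq L^4r$, and both sequences are supported in $[1,n/2]$. In both cases $W\gg n^{31/30}$ and $\sum_i1/k_i\geq31/30$.

\subsection{Mean values for integer variables}
The two lemmas of this subsection are of a classical kind; compare \cite{Da,Va80}.

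\begin{lemma}\label{L:diag}
We have $\int_0^1|f_2\cdots f_s|^2\ll n^\eps W/P_1$.
\end{lemma}

\begin{proof}
In Case I we count solutions of $x_1^2-x_2^2=y_1^k-y_2^k$. The divisor bound gives $O(P_2P_3+n^\eps P_3^2)$, as required.

Case II is Davenport's estimate \cite{Da}, and we recall its proof. We must show that
\[
x_1^3-x_2^3=y_1^3+y_2^3-y_3^3-y_4^3
\]
has $O(P_1^{13/5+\eps})$ solutions. Those with $x_1=x_2$ are acceptable by \eqref{E:fourth}. The others have $|x_1-x_2|\leq J$ with $J\ll P_1^{2/5}$. Their number is $2\int\Phi|f_3|^4$, where
\[
\Phi(\theta):=\sum_{1\leq j\leq J}\sum_xe\big(\theta((x+j)^3-x^3)\big)
\]
and $x,x+j\in(P_1,2P_1]$. By the Cauchy--Schwarz inequality,
\[
|\Phi(\theta)|^2\leq J\sum_{j,x,x'}e\big(3\theta j(x-x')(x+x'+j)\big).
\]
The divisor bound and \eqref{E:fourth} then give
\[
\int|\Phi|^2|f_3|^4\ll n^\eps J(JP_1P_3^2+P_3^4)\ll n^\eps P_1^{18/5}.
\]
Using the Cauchy--Schwarz inequality and \eqref{E:fourth} once more, we get $\int\Phi|f_3|^4\ll n^\eps P_3P_1^{9/5}=n^\eps P_1^{13/5}$.
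\end{proof}

By Dirichlet's theorem, $\fM(\sqrt n)$ is the whole circle. Let $R_0\in(n^{1/100}/2,n^{1/100}]$ be of the form $2^{-j}\sqrt n$, and put $\fM:=\fM(R_0)$.

\begin{lemma}\label{L:minor}
We have $\int_{\theta\notin\fM}|F|^2\ll W^2n^{-1-c}$.
\end{lemma}

\begin{proof}
Let $\fN(R):=\fM(R)\setminus\fM(R/2)$. It suffices to show that
\[
I(R):=\frac n{W^2}\int_{\fN(R)}|F|^2\ll n^{-c}\qquad\text{for }R_0\leq R\leq\sqrt n.
\]
A point of $\fN(R)$ has the form $a/q+\beta$ with $q(1+n|\beta|)\asymp R$. So \eqref{E:major} gives
\begin{equation}\label{E:onN}
f_i\ll P_iR^{-1/k_i}+R^{1/2+\eps}\quad\text{on }\fN(R),\qquad\text{whenever }P_i^{k_i}\asymp n.
\end{equation}

\emph{Case I.} By \eqref{E:onN} we have $|f_2|^2\ll n^{1+\eps}/R$. Since $W^2/n\asymp P_1^2P_3^2$, we get
\[
I(R)\ll\frac{n^{1+\eps}}{RP_1^2P_3^2}\int_{\fN(R)}|f_1f_3|^2.
\]
Suppose that $R\leq n^{3/8}$. Then $f_1\ll P_1R^{-1/3}$ by \eqref{E:onN}, and Lemma \ref{L:mean} applied to $f_3$ yields
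\[
I(R)\ll n^\eps R^{-2/3}(1+R/P_3)\ll n^\eps\big(R^{-2/3}+n^{1/8-1/5}\big).
\]
Suppose that $R>n^{3/8}$. We use the Cauchy--Schwarz inequality, \eqref{E:fourth}, and Lemma \ref{L:mean} applied to $f_3^2$, to get
\[
\int_{\fM(R)}|f_1f_3|^2\ll n^{\eps-1/2}P_1\big(RP_3+R^{1/2}P_3^2\big).
\]
Hence $I(R)\ll n^{1/6+\eps}(P_3^{-1}+R^{-1/2})\ll n^{\eps-1/48}$.

\emph{Case II.} If $R>n^{1/4}$, then $|f_1|^2\ll n^{1/2+\eps}$ by \eqref{E:onN}. Lemma \ref{L:diag} gives $I(R)\ll n^{7/6+\eps}/W\ll n^{\eps-1/30}$.

If $R\leq n^{1/4}$, then $f_1\ll P_1R^{-1/3}$ by \eqref{E:onN}, and $f_3\ll P_3q^{-1/3}$ by \eqref{E:major}. Thus $|F|^2\ll W^2(Rq)^{-4/3}$. The arcs with denominator $q$ have total measure $O(R/n)$, and summing over $q$ gives $I(R)\ll R^{-1/3}$.
\end{proof}

\subsection{Non-concentration on sparse sets of multiples}
The point of the next estimate is that it keeps the full factor $1/D$.

\begin{proposition}\label{P:nonconc}
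If $\CE\subset[n]$ consists of multiples of $D$ and $|\CE|\leq n/(DL^A)$, then
\[
\sum_{m\in\CE}r(n-m)\ll\frac W{DL^{A/2}}.
\]
\end{proposition}

\begin{proof}
Let $K(\theta):=\sum_{m\in\CE}e(m\theta)$. The sum is at most $\int_0^1|FK|$. By Lemma \ref{L:minor} and Parseval's identity, the complement of $\fM$ contributes $O(Wn^{-c})$.

On $\fM$ the first term in \eqref{E:major} dominates. So $|F|\ll\Psi$ there, where
\[
\Psi(a/q+\beta):=Wq^{-31/30}(1+n|\beta|)^{-1}\ \text{ on }\fM,\qquad\Psi:=0\ \text{ elsewhere}.
\]
Let $\widetilde\Psi(\theta):=\E_{j\in[D]}\Psi(\theta+j/D)$. Since $K$ has period $1/D$, we have
\[
\int\Psi|K|=\int\widetilde\Psi|K|\leq\Vert\widetilde\Psi\Vert_2\,|\CE|^{1/2}.
\]
It therefore suffices to prove that $\Vert\widetilde\Psi\Vert_2^2\ll W^2/(nD)$.

Suppose that $\theta$ and $\theta+j/D$ lie in the arcs around $\xi=a/q$ and $\xi'=a'/q'$. Then $\xi+j/D-\xi'$ is within $2R_0/n<1/(qq'D)$ of an integer, so it is an integer. Consequently
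\[
\Vert\widetilde\Psi\Vert_2^2\ll\frac{W^2}{nD}\sum_{\substack{\xi,\xi'\in\Q/\Z\\D\xi=D\xi'}}\big(\operatorname{ord}\xi\cdot\operatorname{ord}\xi'\big)^{-31/30}.
\]
The last sum factors over the primes. If $\ell\nmid D$, its factor is $1+O(\ell^{-16/15})$. If $\ell\mid D$, the $\ell$-components of $\xi,\xi'$ either both have order at most $\ell$, or have a common order $\ell^j$ with $j\geq2$. The factor is then at most
\[
(1+\ell^{-1/30})^2+\sum_{j\geq2}\ell^{1-16j/15}=1+O(\ell^{-1/30}).
\]
There are at most $L$ primes $\ell\mid D$, each larger than $L^A$. So the product is bounded when $A\geq30$.
\end{proof}

\subsection{Level of distribution for prime variables}
Let $\rho(q,b)$ be the probability that $\sum_iu_i^{k_i}\equiv b\pmod q$, where the $u_i$ are independent and uniform in $(\Z/q\Z)^\times$.

\begin{proposition}\label{P:level}
We have
\[
\sum_{\substack{d\leq n^{0.505}\\(d,30D)=1}}\max_b\Big|\sum_{m\equiv b\bmod120Dd}w(m)-W\rho(120Dd,b)\Big|\ll\frac W{DL}.
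\]
\end{proposition}

\begin{proof}
Put
\[
S(q,a):=\prod_i\E_{u\in(\Z/q\Z)^\times}e(au^{k_i}/q),\qquad\Delta(q):=\sideset{}{^*}\sum_a|G(a/q)-WS(q,a)|.
\]
Since $s\geq3$, \eqref{E:complete} gives
\begin{equation}\label{E:S}
S(q,a)\ll q^{-4/3}\qquad\text{for }(a,q)=1.
\end{equation}
Detecting the congruence with additive characters, we see that the term indexed by $d$ is at most $(120Dd)^{-1}\sum_{q\mid120Dd}\Delta(q)$. Write $q=D_1q_1$ with $D_1\mid D$ and $q_1\mid120d$, and sum over $d$. It then suffices to prove that
\begin{equation}\label{E:goal}
\sum_{D_1\mid D}\ \sum_{\substack{q_1\leq120n^{0.505}\\(q_1,D)=1}}\frac{\Delta(D_1q_1)}{q_1}\ll\frac W{L^2}.
\end{equation}

\emph{Small moduli.} The terms with $D_1=1$ and $q_1\leq L^A$ contribute $O(W\exp(-c\sqrt L))$, by the Siegel--Walfisz theorem.

\emph{Intermediate moduli.} For $q\leq n^{1/20}$ the first term in \eqref{E:Ren} dominates, because every $P_i\gg n^{1/5}$. Hence $\Delta(q)\ll WL^Cq^{-1/3}$, with $C$ absolute. The remaining terms with $q\leq n^{1/20}$ thus contribute
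\[
\ll WL^C\Big(\sum_{q_1>L^A}q_1^{-4/3}+\sum_{D_1\mid D,\ D_1>1}D_1^{-1/3}\Big)\ll WL^{C+1-A/3}.
\]
This is acceptable when $A$ is large.

\emph{Large moduli.} The terms with $q>n^{1/20}$ contribute at most $D\sum_{n^{1/20}<q\leq n^{0.51}}\Delta(q)/q$. In view of \eqref{E:S} and $D=n^{o(1)}$, it is enough to show that
\[
T(R):=\sum_{R<q\leq2R}\ \sideset{}{^*}\sum_a|G(a/q)|\ll WRn^{-c}\qquad\text{for }n^{1/20}\leq R\leq n^{0.51}.
\]

Suppose that $R\leq n^{1/3}$. Then $R\ll P_1$ and $R\ll P_2$, so Lemma \ref{L:mean} gives $\norm{g_i}_R^2\ll n^\eps RP_i^2$ for $i=1,2$. Since $P_3^{k_3}\gg n^{4/5}$, \eqref{E:Harman} gives $g_3(a/q)\ll P_3n^{-c}$. We bound $g_4$ trivially if it is present, and the Cauchy--Schwarz inequality yields the claim.

Suppose that $R>n^{1/3}$. The first part of Lemma \ref{L:mean} gives $\norm{g_1}_R^2\ll n^\eps R^2P_1$. The coefficients of $g_2\cdots g_s$ are at most $L^3$ times those of $f_2\cdots f_s$. So the third part of Lemma \ref{L:mean}, combined with Lemma \ref{L:diag}, gives
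\[
\norm{g_2\cdots g_s}_R^2\ll n^\eps(n+R^2)W/P_1.
\]
Therefore
\[
T(R)\ll n^\eps WR\Big(\frac{n+R^2}W\Big)^{1/2}\ll WRn^{\eps-1/150},
\]
where we used $R^2\leq n^{1.02}$ and $W\gg n^{31/30}$. This proves \eqref{E:goal}.
\end{proof}

\section{Waring--Goldbach equations -- Proof of Theorems \ref{T:Five} and \ref{T:Six}}\label{S:End}

Let $n$ satisfy the hypotheses of the relevant theorem. We keep the notation of Section \ref{S:Remaining}.

\subsection{Local densities}
We first check that $\rho(120,n-2)>0$, so that $\rho(120,n-2)\gg1$.
\begin{itemize}
\item Modulo $8$, an odd power of a unit is an arbitrary odd class and an even power is $1$. So $\sum_iu_i^{k_i}$ takes every odd value in Case I and every even value in Case II.
\item Modulo $3$, two odd powers of units already represent every class. The only case with a single odd exponent is $k=4$. There the sum takes the values $0$ and $1$, and $n-2$ is one of these by hypothesis.
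\item Modulo $5$, the term $u_1^3$ is an arbitrary unit and $u_2^{k_2}$ takes at least two values. So every class occurs.
\end{itemize}
For $\ell\geq7$, orthogonality and \eqref{E:S} give $\rho(\ell,n)=1/\ell+O(\ell^{-4/3})$. Replacing $u_1$ by $-u_1$ changes the sum, so $\rho(\ell,n)\leq1/2$. Since $D$ has at most $L$ prime factors, all larger than $L^A$, we also get $\rho(D,n)\asymp1/D$.

\subsection{Sieving for admissible integers}
Consider the integers $m$ with $m\equiv2\pmod{120}$ and $D\mid m$, and give $m$ the weight $w(n-m)$. For $\ell\geq7$ with $\ell\equiv3\pmod4$, call $m$ bad if $\ell\mid m$. These primes do not divide $D$. By the Chinese remainder theorem and Proposition \ref{P:level}, the sieve set-up holds with
\[
Z=W\rho(120,n-2)\rho(D,n)\asymp\frac WD,\qquad h(d)=\rho(d,n),\qquad\sum_{d\leq n^{0.505}}|r_d|\ll\frac W{DL}.
\]
Proposition \ref{P:Sieve}(ii), with $y=\sqrt n$ and $\sigma=1.01$, gives $S(\sqrt n)\gg W/(D\sqrt L)$.

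Let $m$ be a surviving integer of positive weight. Then $0<m<n$, and $m$ has no prime factor $\equiv3\pmod4$ below $\sqrt n$. Since $m/2\equiv1\pmod4$, the number of its prime factors $\equiv3\pmod4$, counted with multiplicity, is even. Two of them would force $m\geq n$, so there are none. Hence $m$ is admissible, and
\begin{equation}\label{E:lower}
\sum_{\substack{m\ \text{admissible}\\D\mid m}}w(n-m)\gg\frac W{D\sqrt L}.
\end{equation}

\subsection{End of the proof}
Let $\CE$ be the exceptional set in part (ii) of Theorem \ref{T:Structure}. By Proposition \ref{P:nonconc} and the bound $w\leq L^4r$, the integers $m\in\CE$ contribute $O(WL^{4-A/2}/D)$ to \eqref{E:lower}. This is negligible, as $A$ is large.

Each tuple of primes is counted in $w$ with weight at most $L^4$. So there are $\gg W/(DL^{9/2})$ tuples of primes $(p_1,\ldots,p_s)$ for which $n-\sum_ip_i^{k_i}$ is a sum of two squares of primes. In Case I we have $W\asymp n^{5/6+1/k}$, which proves Theorem \ref{T:Five}. Case II proves Theorem \ref{T:Six}. \qed

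\section{Further directions}

\subsection{Equations of weight two}
We used that the weight exceeds $2$ in two places: to reach a level of distribution beyond $\sqrt n$, and to save a power of $n$ in Lemma \ref{L:minor}. Both steps fail for the five-variable equations of weight exactly $2$.

\begin{problem}
Solve the Waring--Goldbach equations with exponents $(2,2,2,3,6)$, $(2,2,2,4,4)$, and $(2,2,3,3,3)$ for all large integers that satisfy the local conditions.
\end{problem}

\subsection{Asymptotic formulas}
Our solutions are atypical, since $p_1^2+p_2^2$ is a multiple of $D$. Without this constraint, the diagonal terms in Proposition \ref{P:orth} are too large.

\begin{problem}
Prove the Hardy--Littlewood asymptotic formula for the number of solutions in Theorem \ref{T:Five}.
\end{problem}

\end{document}
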